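\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\wO}{\widetilde{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}

\title{Adversarially Robust Nearest Neighbor Search from\\ Any Oblivious Algorithm, Without Storing the Dataset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

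\begin{abstract}
We consider Approximate Nearest Neighbor (ANN) search against an adversary who picks $n$ points in $d$ dimensions and then asks $Q$ queries adaptively. Known robust algorithms with sublinear worst-case query time keep the dataset, and they multiply the space of an oblivious algorithm by $d$ or by $\sqrt Q$. We show that neither cost is necessary.

Our main theorem takes any oblivious Euclidean ANN algorithm with space $S(n)\poly(d)$ and query time $t(n)\poly(d)$ as a black box. It gives a robust algorithm with $\wO(S(n))$ bits of memory \emph{in total} and query time $\wO(d\cdot t(n))$, losing a factor $1+\eps$ in the approximation. The space depends only polylogarithmically on $d$ and $Q$, and it can be far below the size of the input. In particular, the whole time--space trade-off of data-dependent hashing holds against adaptive queries.

When the dataset is kept, the reduction works in every metric space. With $2^d$ possible queries, it splits a total overhead of $\wO(\min\{d,Q\})$ between space and time in any desired way, and we prove that no black-box reduction does better. Finally, we extend the connection between fairness and robustness to estimation: every data structure for approximating sums of nonnegative weights can be made robust by exact sampling.
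\end{abstract}

\tableofcontents

\section{Introduction}
Most fast data structures are randomized, and their analysis assumes that queries are chosen independently of the random bits. This is the \textbf{oblivious} setting. The assumption fails once a query depends on an earlier answer, which is the normal situation inside a larger algorithm. An \textbf{adaptive adversary} can use the answers to learn the random bits and then ask a query on which those bits are bad \citep{HW13}.

The generic remedies are based on replication. For an \textbf{estimation problem}, $\wO(\sqrt Q)$ copies combined through differential privacy survive $Q$ adaptive queries \citep{HKMMS22}. If there are only $2^d$ possible queries, then $O(d)$ copies ensure that most copies are right on every one of them \citep{KOR00,CN20}. This second remedy also applies to \textbf{search problems} whose answers can be checked. The central example is the following.

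\begin{definition}[The $(c,r)$-ANN problem]
Preprocess points $p_1,\dots,p_n$ of a metric space so that, given a query $q$, one can return either $\perp$ or the index of a point within distance $cr$ of $q$. The answer $\perp$ is allowed only if no point lies within distance $r$ of $q$.
\end{definition}

Oblivious Euclidean ANN is solved in two steps. A Johnson--Lindenstrauss (JL) map reduces the dimension to $O(\log n)$, after which the original points can be thrown away. Hashing then gives space $n^{1+\rho+o(1)}$ and query time $n^{\rho+o(1)}$, with $\rho=1/(2c^2-1)$ \citep{IM98,AR15,ALRW17}. Both steps can be attacked: see \citet{HW13} and \citet{CS26} for linear maps, and \citet{KMS24} for hashing.

\citet{AHKO26} recently gave robust algorithms for high dimensions. Their best worst-case bound has an extra factor $\sqrt Q$ in the space, and its exponent is $\Theta(\log\log c/\log c)$. Like the other robust algorithms, it needs the original points to compute distances. They ask for lower bounds on robust algorithms, and whether their link between fairness and robustness extends to estimation. Behind these results lies the following question:
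\begin{center}
\textit{Does searching against an adaptive adversary require more space than searching obliviously?}
\end{center}
For Euclidean ANN we show that it does not, up to polylogarithmic factors, whatever the best oblivious algorithm may be.

\subsection{Roadmap and Discussion}
The difficulty lies in the points at distance between $r$ and $cr$, which we call \emph{gray}. Whether a gray point is reported, and which one, depends on the random bits. An algorithm that always reported the first point within distance $r$ would leak nothing, but gray points can hide that point from an approximate data structure.

We use two data structures. The \emph{public} one consists of about $d$ copies of the oblivious algorithm, each built on a sample of only $n/d$ points. It costs no more than one full copy, and its guarantee survives even if the adversary learns all of it. If a random sample often produces a valid answer, the public structure finds one. Otherwise, we show that only about $d$ points can noticeably influence the oblivious algorithm. A \emph{secret} structure then finds all of them by group testing, so the first point within distance $r$ can be reported after all. In short:
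\begin{center}
\textbf{Valid answers are common enough to sample or rare enough to list.}
\end{center}
This argument, in Section~\ref{sec:search}, uses no geometry.

The dataset is still needed to check candidates. In Section~\ref{sec:monitor} we replace each point by a \emph{monitor} of polylogarithmic size, which updates itself as the adversary attacks it. The monitor's memory changes only on queries that are close to its point. This allows the secret structure to skip almost all monitors without leaving any trace. Section~\ref{sec:euclid} combines the two ingredients. Sections~\ref{sec:lower} and~\ref{sec:sums} treat lower bounds and estimation.

\subsection{Our Results and Techniques}
Points and queries in Euclidean space come from $\{-\Delta,\dots,\Delta\}^d$. The notation $\wO$ hides factors polynomial in $1/\eps$ and $\log(ndQ\Delta/\delta)$, where $\delta$ is the failure probability.

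\paragraph{Robust Search Without the Dataset}
Our main result is a black-box reduction from adaptive to oblivious search.

\begin{theorem}\label{thm:main}
Suppose that Euclidean $(c,r)$-ANN has, for every $r$, an oblivious algorithm that uses $S(m)\poly(b)$ bits and query time $t(m)\poly(b)$ on $m$ points of $b$ bits each. Assume that $S(m)/m\ge1$ and $t(m)\ge 1$ are nondecreasing. Then for all $\eps,\delta\in(0,1)$ and all $d,Q$ there is a $\delta$-robust algorithm for $((1+\eps)c,r)$-ANN with
\[
\wO(S(n))\text{ bits of memory in total}\qquad\text{and query time }\ \wO(d\cdot t(n)).
\]
More generally, for every integer $1\le K\le n$ there is one with $\wO((K+d)\,S(n/K))$ bits and query time $\wO(d+K\,t(n/K))$.
\end{theorem}

We can apply the theorem to the data structures of \citet{ALRW17}. These have space $m^{1+\rho_u+o(1)}$ and query time $m^{\rho_q+o(1)}$, up to factors polynomial in $b$, under the condition below.

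\begin{corollary}\label{cor:main}
Fix $c>1$, $\eps>0$ and $\rho_q,\rho_u\ge0$ with $c^2\sqrt{\rho_q}+(c^2-1)\sqrt{\rho_u}\ge\sqrt{2c^2-1}$. Robust Euclidean $((1+\eps)c,r)$-ANN can be solved with $\wO(n^{1+\rho_u+o(1)})$ bits and query time $\wO(d\,n^{\rho_q+o(1)})$.
\end{corollary}

The balanced exponent is $1/(2c^2-1)$. It becomes $1/(2c-1)$ for Hamming distance, which is a squared Euclidean distance. At one end of the curve, the structure has $n^{o(1)}$ bits per point even when $d$ and $Q$ are large polynomials in $n$. No structure that is correct on \emph{all} queries can be this small: it would locate every point of a well-separated dataset up to distance $cr$, which takes $\Omega(nd)$ bits in general.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Algorithm} & Query Time & Total Space\\ \hline
Oblivious (JL and hashing) & $d+n^\rho$ & $n^{1+\rho}$\\ \hline
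For-all \citep{CN24} & $d+n^\rho$ & $d\,n^{1+\rho}$\\ \hline
\citet{FFLSWZ25} & $d\,s\,n^\rho$ & $nd+\sqrt Q\,s\,n^{1+\rho}$\\ \hline
Fairness \citep{AHKO26} & $d\,(n^\rho+D)$ & $nd+n^{1+\rho}$\\ \hline
Concentric annuli \citep{AHKO26} & $d\,n^\beta$ & $nd+\sqrt Q\,n^{1+\beta}$\\ \hline
Theorem~\ref{thm:main}, $K=d$ & $d\,(n/d)^\rho$ & $n\,(n/d)^\rho$\\ \hline
Theorem~\ref{thm:main}, $K=\lceil d/n^\rho\rceil$ & $d+n^\rho$ & $n^{1+\rho}\min\{d,n^\rho\}$\\ \hline
\end{tabular}
\caption{ANN for $d\le n$, omitting polylogarithmic and $n^{o(1)}$ factors. Here $\rho$ is the exponent of the underlying oblivious algorithm and $\beta=\Theta(\log\log c/\log c)$. The density parameters $s$ and $D$ can be as large as $n$.}
\label{table:comparison}
\end{table}

\paragraph{Every Metric Space}
The public and secret structures work for any \emph{witness search problem} (Definition~\ref{def:witness}). This class includes ANN in every metric space, with no loss in the approximation.

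\begin{theorem}\label{thm:general}
Consider a witness search problem with query set $U$, and any oblivious scheme for it. Let $\Lambda=\min\{\log_2|U|,Q\}$ and $1\le K\le n$. There is a $\delta$-robust algorithm that stores the dataset, $\wO(n)$ further bits, and $\wO(K+\Lambda)$ oblivious structures on at most $n/K$ points each. It answers a query with $\wO(K)$ checks and calls to these structures.
\end{theorem}

Thus each point is stored $\wO(1+\Lambda/K)$ times on average. The case $K=1$ is replication, and at $K=\Lambda$ the space overhead disappears.

\paragraph{A Matching Lower Bound}
In general, the product of the two overheads cannot be reduced. A \emph{$(\sigma,\kappa)$-reduction} builds oblivious structures on $\sigma n$ points in total and makes $\kappa$ calls and checks per query (Section~\ref{sec:lower}).

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that the following holds for all integers $\sigma,\kappa\ge1$ and $n\ge C\sigma\kappa^3\log(2\sigma\kappa)$. For every $(\sigma,\kappa)$-reduction there are an instance of $(2,1)$-ANN in a finite metric space with $\log_2|U|\le C\sigma\kappa$, an oblivious scheme for it, and an adversary that causes an error with probability at least $0.9$ using at most $C\sigma\kappa$ queries.
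\end{theorem}

In this range, a robust black-box reduction therefore needs $\sigma\kappa=\Omega(\Lambda)$. Theorem~\ref{thm:main} also makes $\wO(d)$ calls, but they are made in low dimension, where each is cheap.

\paragraph{Fairness and Estimation}
Sums have no gray zone, and for them no dependence on $\Lambda$ is needed. Let $w(q,p)\ge0$ be a weight that can be evaluated from $q$ and $p$, and put $Z_A(q)=\sum_{p\in A}w(q,p)$.

\begin{theorem}\label{thm:sums}
Let $n=2^h\ge 2$. Suppose an oblivious structure of size $S(|A|)$ estimates $Z_A(q)$ within a factor $1\pm\frac1{10h}$. Then there is a $\delta$-robust algorithm that estimates the sum over the dataset within a factor $1\pm\eps$. It stores the dataset and $\wO(\sum_{j=0}^h2^jS(n/2^j))$ bits, and it makes $\wO(1)$ calls and weight evaluations per query. If the oblivious structure supports updates, so does the robust one, with $\wO(1)$ calls per update, even when updates are chosen adaptively.
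\end{theorem}

\begin{remark}[What We Do Not Prove]
Theorem~\ref{thm:main} gives the oblivious space bound with query time $d\cdot t(n)$, whereas an oblivious algorithm can reach $d+t(n)$ after dimension reduction. We reach that time only with the extra space shown in Table~\ref{table:comparison}. Our search algorithms do not handle adaptively chosen updates. All our algorithms assume that the adversary sees answers, but not running times or memory.
\end{remark}

\section{Related and Concurrent Work}
For-all guarantees for ANN go back to \citet{KOR00}. They were developed by \citet{CN20,CN24} and used for clustering by \citet{BDF24}. Las Vegas structures \citep{Ahle17,Wei19} never miss a neighbor, but their time bounds are for oblivious queries. \citet{KPP26} give a deterministic structure with approximation $O(\eps^{-2}\log\log n)$ and space $\wO(n^{1+\eps}\poly(d))$. \citet{BGG26} study robust furthest neighbor search. Oblivious ANN in very little space was studied by \citet{IW18}, and the monograph of \citet{WZ26} surveys robustness in general.

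Our monitor adapts the estimator--corrector--learner method of \citet{GLWYZ26}, which estimates $F_2$ robustly in turnstile streams using polylogarithmic space; see also \citet{GLL26}. Running that algorithm once per point already gives robust ANN in $\wO(n)$ bits, but every query then visits all $n$ points. Sublinear time requires an estimator that can be skipped without any observable effect, and this is the property we add. We analyze it with the computation paths argument of \citet{BJWY22}. Attacks on linear sketches \citep{HW13,CS26} do not apply, because the memory of a monitor depends on the history of queries.

Our group testing procedure follows the binary splitting approach of \citet{CN20b} and \citet{PS20}. The new issue here is that the tests are answered by an arbitrary algorithm, which may treat gray points in any way it likes. Hiding a sketch behind an exact check of its candidates is a familiar device in optimization \citep{BLSS20}. Theorem~\ref{thm:sums} uses the reduction from sampling to approximate counting of \citet{JVV86}. Exact simulation of a distribution from oblivious estimates was used for robustness by \citet{BGJ22}. \citet{BKM22} proved oracle separations between oblivious and adaptive dynamic algorithms, while Theorem~\ref{thm:lower} concerns static search.

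\subsection{Comparison with \texorpdfstring{\citet{AHKO26}}{Andoni et al. (2026)}}
\begin{description}
\item[Methodology] They observe that fair sampling \citep{AHMPS22} is robust, because its answers are independent of the preprocessing. Our secret structure is protected by the same principle. For dense neighborhoods they use differential privacy and concentric annuli, and we use public samples.
\item[Assumptions] Their algorithms are built from locality-sensitive hashing and keep the dataset. Ours accepts any oblivious algorithm. In Euclidean space it discards the dataset, but it modifies its memory while answering queries.
\item[Performance] In Euclidean space, we remove the factor $\sqrt Q$ and the term $nd$ from their worst-case space bound, and we lower the exponent from $\Theta(\log\log c/\log c)$ to $1/(2c^2-1)$.
\end{description}

\section{Preliminaries}
Appendix~\ref{app:notation} lists the main notation.

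\paragraph{The Adversarial Robustness Model}
We use the usual game between an algorithm and a computationally unbounded adversary.

\begin{definition}
The adversary chooses a dataset, and the algorithm preprocesses it using private randomness. In each of $Q$ rounds, the adversary chooses a query as a function of all earlier answers. The algorithm answers it, and may toss new coins and modify its memory while doing so. The algorithm is \textbf{$\delta$-robust} if, against every adversary, with probability at least $1-\delta$ all answers are correct and the stated resource bounds hold.
\end{definition}

By averaging, we may assume that the adversary is deterministic. Space refers to the memory of the data structure and excludes the current query.

\paragraph{Witness Search and Oblivious Schemes}
\begin{definition}\label{def:witness}
A \textbf{witness search problem} has a finite set $U$ of queries and classifies each pair of a query and a point as \emph{near}, \emph{gray} or \emph{far}. A \emph{check} reveals the class of one pair. A \emph{witness} for $q$ is a point that is not far from $q$. An answer is correct if it is a witness in the dataset, or if it is $\perp$ and the dataset has no near point.
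\end{definition}

An \textbf{oblivious scheme} builds a structure $\cD(A,\omega)$ from a set of points $A$ and a random seed $\omega$. For every fixed $A$ and $q$, the answer $\cD(A,\omega)(q)$ is correct with probability at least $2/3$. We regard all coins of the scheme as part of the seed, and we make its resource bounds worst-case by aborting. Repeating the scheme $O(\log(1/\delta_0))$ times and checking the answers reduces its error to any desired $\delta_0$.

\paragraph{Dimension Reduction}
We need JL maps with short descriptions.

\begin{lemma}[\citealp{CW09}]\label{lem:jl}
Let $k=O(\gamma^{-2}\log(1/\beta))$ be large enough. Let $\Pi$ be $k^{-1/2}$ times a $k\times d$ matrix of $O(\log(1/\beta))$-wise independent uniform signs. For every fixed $z\in\mathbb R^d$, with probability at least $1-\beta$ we have $\|\Pi z\|^2=(1\pm\gamma)\|z\|^2$.
\end{lemma}

We call $\Pi$ a \emph{$(\gamma,\beta)$-JL map}. It is described by $\poly(k\log d)$ bits and can be applied with $d\cdot\poly(k\log d)$ arithmetic operations. We store $\sqrt k\,\Pi z$, so that integer vectors have integer sketches.

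\section{Robust Searching Without Replication}\label{sec:search}
Fix a witness search problem, a dataset, and an oblivious scheme with error $\delta_0$, to be chosen below. Let $m=2^h$ be the largest power of two that is at most $n/K$. After replacing $K$ by $\lceil n/m\rceil\le2K$ and repeating some points, we may assume $n=Km$.

Arrange the points in an array with $m$ rows and $K$ columns. For $0\le j\le h$, cut the rows into $2^j$ equal \emph{bands} of consecutive rows. A \emph{level-$j$ block} is the intersection of a band with a column. Thus level $0$ has $K$ blocks, each block splits into two at the next level, and the blocks of level $h$ are single points. A \emph{level-$j$ sample} is the union of one uniformly random block from each band, chosen independently. It contains exactly $m$ points.

\begin{definition}[Heavy Queries]
Let $\theta=\frac1{100(h+1)}$. A query $q$ is \textbf{heavy} if there is a level $j$ such that $\cD(A,\omega)(q)$ is a witness with probability at least $\theta$, over a level-$j$ sample $A$ and an independent seed $\omega$. Otherwise $q$ is \textbf{light}.
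\end{definition}

Algorithm~\ref{alg:parts} describes the two parts of the data structure. Its parameters are
\[
N=\Big\lceil\tfrac8\theta\ln\tfrac{10(h+1)|U|}{\delta}\Big\rceil,\quad
T=\lceil2K\ln(40n)\rceil,\quad
J=\Big\lceil\log_4\tfrac{20Q}\delta\Big\rceil,\quad
\delta_0=\min\Big\{\theta,\tfrac{\delta}{20QJT(h+1)}\Big\}.
\]

\begin{algorithm}[h]
\caption{The public and secret parts}\label{alg:parts}
\begin{algorithmic}[1]
\Procedure{Initialize}{}
\State \emph{Public part:} for each level, build $\cD(A,\omega)$ for $N$ independent pairs $(A,\omega)$.
\State \emph{Secret part:} make $J$ independent repetitions of the next step.
\State \quad Draw one seed $\omega$. For each level, build $\cD(A,\omega)$ for $T$ independent samples $A$.
\EndProcedure
\Procedure{Public}{$q$}
\State At each level, draw $\lceil\frac2\theta\ln\frac{10Q}\delta\rceil$ public structures independently, with fresh coins.
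\State \Return the list of points that they return on $q$.
\EndProcedure
\Procedure{Secret}{$q$}
\For{each repetition}
\State Ask $q$ to all its structures. Call a sample \emph{negative} if the answer is $\perp$.
\State Let $L$ be the set of all level-$0$ blocks.
\For{$j=0,\dots,h$}
\State Remove from $L$ every block contained in a negative level-$j$ sample.
\State If $|L|>K$, abandon this repetition and go to the next one.
\State If $j=h$, \Return $L$. Otherwise replace each block of $L$ by its two halves.
\EndFor
\EndFor
\State \Return the empty list.
\EndProcedure
\end{algorithmic}
\end{algorithm}

For each block we store the list of secret samples of its level that contain it. These lists take $\wO(n)$ bits in total. Each has expected length $T/K$ per repetition, so by a Chernoff bound all have length $\wO(1)$, except with probability $\delta/10$. Altogether there are $\wO(K+\log|U|)$ structures on $m$ points. \textsc{Public} makes $\wO(1)$ calls. \textsc{Secret} makes $\wO(K)$ calls, which involve only $J$ different seeds, and does $\wO(K)$ additional work.

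\subsection{Analysis}
\begin{lemma}[Heavy Queries]\label{lem:heavy}
With probability at least $1-\delta/10$ over the public part, the following holds for all heavy $q\in U$ at once. The list $\textsc{Public}(q)$ contains a witness with probability at least $1-\delta/(10Q)$ over its fresh coins.
\end{lemma}
\begin{proof}
Let $q$ be heavy at level $j$. By a Chernoff bound, at least $\theta N/2$ of the public structures at that level return a witness, except with probability $e^{-\theta N/8}$. Take a union bound over $U$. For such a query, each fresh draw succeeds with probability at least $\theta/2$.
\end{proof}

The next lemma is the key to treating the oblivious scheme as a black box. It makes no assumption about how the scheme behaves on gray points.

\begin{lemma}[Light Queries]\label{lem:light}
Fix a light query $q$. With probability at least $1-\delta/(10Q)$ over the secret part, $\textsc{Secret}(q)$ returns at most $K$ points, among which are all points near $q$.
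\end{lemma}
\begin{proof}
Except with probability $JT(h+1)\delta_0\le\delta/(20Q)$, all secret structures answer $q$ correctly. Then no negative sample contains a near point, so near points are never removed. Since $4^{-J}\le\delta/(20Q)$, it remains to show that a repetition is abandoned with probability at most $1/4$.

For a seed $\omega$, let $\pi_j(\omega)$ be the probability that $\cD(A,\omega)(q)\ne\perp$ for a level-$j$ sample $A$. An answer other than $\perp$ is a witness or an error, so $\EE_\omega\pi_j(\omega)\le\theta+\delta_0\le2\theta$. By Markov's inequality and a union bound over levels, with probability at least $4/5$ we have $\pi_j(\omega)\le1/10$ for every $j$. Fix such a seed.

Fix a level $j$, write $\pi=\pi_j(\omega)$, and let $Y$ indicate that the answer is not $\perp$. For a block $B$ let $\pi_B=\Pr[Y=1\mid B\subseteq A]$. Call $B$ \emph{suspicious} if $\pi_B\ge1/2$. The variable $Y$ is a function of the independent choices $X_1,\dots,X_{2^j}$ made in the bands. The variables $\EE[Y\mid X_a]-\pi$ are the projections of $Y-\pi$ onto mutually orthogonal subspaces of $L^2$. Bessel's inequality therefore gives
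\[
\frac1K\sum_B(\pi_B-\pi)^2=\sum_a\EE\big[(\EE[Y\mid X_a]-\pi)^2\big]\le\operatorname{Var}(Y)\le\frac1{10}.
\]
A suspicious block contributes at least $0.16/K$ to the left side. Hence each level has fewer than $K$ suspicious blocks.

If $B$ is not suspicious, each sample of its level contains $B$ and is negative with probability at least $1/(2K)$. So $B$ lies in no negative sample with probability at most $e^{-T/(2K)}\le1/(40n)$. There are fewer than $2n$ blocks in all. With probability at least $19/20$, only suspicious blocks survive, and the repetition is not abandoned. The total failure probability is at most $1/5+1/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Given $q$, check the points in $\textsc{Public}(q)$ and return the first witness. If there is none, check the points in $\textsc{Secret}(q)$ and return the near point of least index, or $\perp$ if none is near.

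Compare this with an \emph{ideal} algorithm, which uses the same public part and coins but replaces $\textsc{Secret}(q)$ by the whole dataset. The ideal algorithm is always correct, and the queries asked in the ideal game are independent of the secret part. Apply Lemmas~\ref{lem:heavy} and~\ref{lem:light} to these queries. With probability at least $1-3\delta/10$, every heavy query is answered by the public part, and for every light query the secret list contains all near points. On this event, induction on the rounds shows that the real and ideal games have the same transcript.

Finally, a deterministic adversary has at most $Q(n+1)^Q$ possible queries, because each query is determined by the earlier answers. Lemma~\ref{lem:heavy} is needed only for these, so $|U|$ may be replaced by $\min\{|U|,Q(n+1)^Q\}$ in the choice of $N$.
\end{proof}

\section{Replacing Points by Monitors}\label{sec:monitor}
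A \emph{monitor} for a point $p$ receives calls $(q,\tau)$ and answers either \textsc{alarm} or \textsc{silent}.

\begin{theorem}\label{thm:monitor}
Let $p\in\{-\Delta,\dots,\Delta\}^d$, $R>0$ and $\eta,\delta\in(0,1)$. There is a monitor that uses $\poly(\log(dQ\Delta/\delta)/\eta)$ bits, and $d$ times as much time per call, with the following properties.
\begin{enumerate}[itemsep=0pt]
\item A call answered \textsc{silent} leaves the memory unchanged.
\item Against any adversary making at most $Q$ adaptive calls with $\tau\le R$, with probability at least $1-\delta$ it answers \textsc{alarm} whenever $\|q-p\|^2\le\tau$ and \textsc{silent} whenever $\|q-p\|^2>\tau+\eta R$.
\end{enumerate}
\end{theorem}

We say that the monitor has \emph{range} $R$ and \emph{slack} $\eta R$. The idea is as follows. A sketch of $p$ stays reliable only if it rarely affects the answers. So the monitor predicts its answers from a \emph{guide} $g$, a combination of recent queries, and it overrules the prediction only when the sketch shows it to be clearly wrong. Each such correction moves $g$ closer to $p$, so corrections are few. The guide is itself stored in a monitor. That monitor can be replaced regularly, since a new guide can be made from a query.

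\subsection{Construction}
Rescale so that $R=1$. Let $H=\lceil\log_2Q\rceil$, let $\gamma$ be the largest power of two that is at most $\eta/(20(H+1))$, and put $s_\ell=12\gamma(\ell+1)$.

The monitor is a chain of \emph{nodes}. Each node has a level $\ell$ and a \emph{target} vector $v$, and it has at most one child, of level $\ell-1$. The root has level $H$ and target $p$, and initially it has no child. A node stores an alarm counter, its own fresh $(\gamma/8,\beta)$-JL map $\Pi$, and the sketch $\Pi v$. The value of $\beta$ is chosen below. If the node has a child with target $g$, it also stores $\Pi g$ and the number $y$ obtained by rounding $\|\Pi g-\Pi v\|^2$ to the nearest multiple of $\gamma$. No target is stored explicitly.

\begin{algorithm}[h]
\caption{A call $(q,\tau)$ to a node of level $\ell$}\label{alg:monitor}
\begin{algorithmic}[1]
\State $x\gets\|\Pi q-\Pi v\|^2$
\If{the node has no child}
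\State If $x>\tau+\gamma$, \Return \textsc{silent}.
\State \emph{Correction of type $0$:} if $\ell\ge1$, create a child with target $g=q$. \Return \textsc{alarm}.
\EndIf
\State $z\gets\tau+s_{\ell-1}$. If $x>z+11\gamma$, \Return \textsc{silent}.
\State Make the call $(q,\ \tau-y+5\gamma)$ to the child.
\If{the child is silent and $x\le\tau+\gamma$}
\State \emph{Correction of type $+$:} move the child to $g\gets g+\frac\gamma8(q-g)$. \Return \textsc{alarm}.
\ElsIf{the child raises an alarm and $x>z+9\gamma$}
\State \emph{Correction of type $-$:} move the child to $g\gets g-\frac\gamma8(q-g)$. \Return \textsc{alarm}.
\EndIf
\State \Return the child's answer.
\end{algorithmic}
\end{algorithm}

A node answers calls by Algorithm~\ref{alg:monitor}, with three further rules.
\begin{itemize}[itemsep=0pt]
\item After creating or moving its child, a node recomputes $y$.
\item A node that is moved deletes all its descendants.
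\item At the end of a call, a node of level $\ell$ deletes its child, with all descendants, if that child has raised $2^{\ell-1}$ alarms.
\end{itemize}
Moves are linear, so they can be applied to the sketches of $g$ held by the node and by its child. Whenever a child raises an alarm, so does its parent. By induction on the level, a silent call changes nothing, which is the first property in Theorem~\ref{thm:monitor}.

\subsection{Analysis}
Call an estimate $\|\Pi q-\Pi v\|^2$ or $\|\Pi g-\Pi v\|^2$ \emph{accurate} if its relative error is at most $\gamma/8$. Thresholds grow by at most $5\gamma$ per level, so $\tau+s_\ell\le2$ in every call. All comparisons are therefore with numbers at most $2$, and in them an accurate $x$ may be treated as having additive error at most $\gamma/2$. Let $M=16/\gamma^2$.

\begin{claim}\label{claim:progress}
As long as all estimates are accurate, the following hold for every node, say of level $\ell$.
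\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item It raises an alarm if $\|q-v\|^2\le\tau$, and it is silent if $\|q-v\|^2>\tau+s_\ell$.
\item It is moved at most $M$ times.
\item It makes at most $(M+3)(M+1)$ corrections.
\end{enumerate}
\end{claim}
\begin{proof}
(a) If $\|q-v\|^2\le\tau$, then $x\le\tau+\gamma$, and every branch raises an alarm. Conversely, an alarm requires $x\le\tau+\gamma$ or $x\le\tau+s_{\ell-1}+11\gamma$. Either gives $\|q-v\|^2\le\tau+s_\ell$.

(b) Consider a node with target $v$ and a child with target $g$. The vector $v$ is fixed during the life of the child. By (a), $\|g-v\|^2\le2$ when the child is created. As long as this bound holds, $y=\|g-v\|^2\pm\gamma$. Put
\[
I=\langle q-g,\,v-g\rangle=\tfrac12\big(\|q-g\|^2+\|g-v\|^2-\|q-v\|^2\big).
\]
In a correction of type $+$, part (a) for the child gives $\|q-g\|^2>\tau-y+5\gamma$, and we have $\|q-v\|^2\le\tau+2\gamma$. Hence $I>\gamma$. In a correction of type $-$, it gives $\|q-g\|^2\le z-y+5\gamma$, and we have $\|q-v\|^2>z+8\gamma$. Hence $I<-\gamma$.

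In both cases the node raises an alarm, so $\|q-v\|^2\le2$ and $\|q-g\|^2\le8$. The step $\lambda=\pm\gamma/8$ has the sign of $I$, and therefore
\[
\|g+\lambda(q-g)-v\|^2=\|g-v\|^2-2\lambda I+\lambda^2\|q-g\|^2\le\|g-v\|^2-\gamma^2/8 .
\]
So the bound $\|g-v\|^2\le 2$ persists, and the child is moved at most $M$ times. The root is never moved.

(c) A node of level $\ell$ raises at most $2^\ell$ alarms in its life. This settles $\ell=0$. For $\ell\ge1$, the node loses a child at most twice because of the child's alarm count, and at most $M$ times because it is moved. So it has at most $M+3$ children. Each accounts for one correction of type $0$ and at most $M$ others.
\end{proof}

\begin{claim}\label{claim:paths}
For a suitable $\beta$ with $\log(1/\beta)=O(M^2\log(Q/\gamma)+\log(1/\delta))$, all estimates are accurate with probability at least $1-\delta$.
\end{claim}
\begin{proof}
Name each node by its level and the round of its creation, and regard all JL maps as drawn in advance. Fix a name $\nu$ and the maps of all other nodes. We bound the probability, over the map $\Pi$ of $\nu$, that $\nu$ makes the first inaccurate estimate.

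The \emph{log} of $\nu$ lists the round, the type and the new value of $y$ for each of its corrections. Given a log, we can replay the game without knowing $\Pi$, using the true targets. In a round listed in the log, $\nu$ calls its child if it has one and then performs the listed correction. In any other round in which it is called, $\nu$ is silent if it has no child or if $\|q-v\|^2>z+10\gamma$. Otherwise it calls its child and repeats the answer.

While estimates are accurate, the replay of the true log agrees with the real game. This is clear for corrections and for calls made when $\nu$ has no child. The remaining calls fall into three cases.
\begin{itemize}[itemsep=0pt]
\item If $x>z+11\gamma$, then $\|q-v\|^2>z+10\gamma$. Both versions are silent.
\item If the child is called and is silent, both versions are silent and no memory changes. It does not matter whether the replay calls the child.
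\item If the child raises an alarm and there is no correction, then $x\le z+9\gamma$, so $\|q-v\|^2\le z+10\gamma$. The replay makes the same call and gets the same answer.
\end{itemize}

Suppose that $\nu$ makes the first inaccurate estimate. The vector concerned is $q-v$ or $g-v$ in the replay of the log so far. Here we append the current correction, if there is one, with an arbitrary value of $y$. By Claim~\ref{claim:progress}, this log has at most $(M+3)(M+1)+1$ entries. There are at most $(20Q/\gamma)^{(M+3)(M+1)+1}$ such logs, and each determines at most $2Q$ vectors independently of $\Pi$. Apply Lemma~\ref{lem:jl} with a union bound over these vectors and the at most $(H+1)(Q+1)$ names.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monitor}]
Correctness follows from Claims~\ref{claim:progress} and~\ref{claim:paths}, since $s_H\le\eta$. At most $H+1$ nodes exist at a time, and each map has $\poly(\log(Q/\delta)/\eta)$ rows. Every target other than $p$ is a combination of at most $M+1$ queries, with dyadic coefficients of $O(M\log(1/\gamma))$ bits. So the sketches can be stored exactly within the stated space. A call applies each map to $q$ a constant number of times.
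\end{proof}

\section{Robust Euclidean ANN Without the Dataset}\label{sec:euclid}
We now prove Theorem~\ref{thm:main}. Assume $\eps\le1/10$. We obtain approximation $(1+O(\eps))c$, which suffices after rescaling $\eps$. For a query $q$, write $x_i=\|q-p_i\|^2$. We use the witness search problem in which $p_i$ is near if $x_i\le(1+\eps)r^2$, and far if
\[
x_i>F:=c^2r^2\,\frac{(1+\eps)^2}{1-\eps}.
\]
It has $\log|U|=\wO(d)$.

\paragraph{The oblivious scheme}
The seed contains an $(\eps,\delta_0/(2n))$-JL map $\Pi$. The structure for $A$ consists of the projected points $\Pi A$ and $O(\log(1/\delta_0))$ copies of the given algorithm on $\Pi A$, with radius $(1+\eps)r$. Their answers are checked in the projected space.

Suppose $\Pi$ preserves the squared distances from $q$ within $1\pm\eps$. Then near points are within projected distance $(1+\eps)r$, and points within projected distance $c(1+\eps)r$ are not far. So the scheme has error at most $\delta_0$. Projected points have $\wO(1)$ bits, so a structure on $m$ points takes $\wO(S(m))$ bits and answers in time $\wO(t(m))$ once $\Pi q$ is known.

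\paragraph{The data structure}
Let $G_{\max}=\lceil\log_2(10nQ/\delta)\rceil$ and $u=\eps r^2/G_{\max}$. We store the following independent components and then discard the dataset.
\begin{itemize}[itemsep=0pt]
\item The public and secret parts of Algorithm~\ref{alg:parts} for the scheme above.
\item A secret $(u/(4r^2),\,\delta/(10nQ))$-JL map $\Pi^*$ and all the vectors $\Pi^*p_i$.
\item For each $i$, a monitor $\cV_i$ with range $F$ and slack $\eps F$, and a monitor $\cM_i$ with range $2r^2$ and slack $u$. Each has failure probability $\delta/(20n)$.
\end{itemize}

Algorithm~\ref{alg:euclid} answers queries. The secret list may contain $K$ points, and calling all their monitors would take time $Kd$. The random thresholds ensure that we call only a few.

\begin{algorithm}[h]
\caption{Robust Euclidean ANN}\label{alg:euclid}
\begin{algorithmic}[1]
\For{each distinct $i$ in $\textsc{Public}(q)$}
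\State If $\cV_i(q,F)$ raises an alarm, \Return $i$.
\EndFor
\For{each $i$ in $\textsc{Secret}(q)$, in increasing order}\label{line:second}
\State Draw a fresh integer $G_i\ge0$ with $\Pr[G_i\ge a]=2^{-a}$ for $a=0,1,2,\dots$
\State $\tau_i\gets r^2+uG_i$ and $\tilde x_i\gets\|\Pi^*q-\Pi^*p_i\|^2$.
\If{$\tilde x_i\le\tau_i+2u$}\label{line:filter}
\State If $\cM_i(q,\tau_i)$ raises an alarm, \Return $i$.
\EndIf
\EndFor
\State \Return $\perp$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define an \emph{ideal} algorithm by letting the loop in Line~\ref{line:second} run over all $i\in[n]$ and omitting the test in Line~\ref{line:filter}. Couple it with the real algorithm by using the same components and coins. The ideal game uses neither the secret part nor $\Pi^*$, so its queries are independent of both.

Except with probability $6\delta/10$, the following hold throughout the ideal game.
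\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item Every $G_i$ is less than $G_{\max}$, so $\tau_i+u\le(1+\eps)r^2$.
\item All monitors answer correctly. For each monitor we apply Theorem~\ref{thm:monitor}, treating the rest of the game as its adversary and stopping if (i) fails.
\item For each heavy query, the public list contains a witness (Lemma~\ref{lem:heavy}).
\item For each light query, the secret list contains all near points (Lemma~\ref{lem:light}).
\item Every $\tilde x_i$ equals $x_i$ up to relative error $u/(4r^2)$ (Lemma~\ref{lem:jl}).
\end{enumerate}
Assume that these events occur.

\emph{The ideal algorithm is correct.} If it returns $i$, then $x_i\le(1+\eps)F$ or $x_i\le\tau_i+u\le(1+\eps)r^2$. Either way $p_i$ is within distance $(1+O(\eps))cr$. If some $x_i$ is at most $r^2$, then $\cM_i$ raises an alarm when called, so the answer is not $\perp$.

\emph{The two games agree.} Suppose they agree before some round, including the contents of all monitors. The first loop is then identical. If it returns nothing, the query is light by (ii) and (iii). Consider any $i$ with $x_i\le\tau_i+u$. This point is near by (i), so it is in the secret list by (iv). By (v) it also satisfies $\tilde x_i\le x_i+u\le\tau_i+2u$. Hence the real algorithm skips only indices with $x_i>\tau_i+u$. In the ideal game their monitors are silent, and so their memory does not change. The two algorithms therefore give the same answer and leave all monitors in the same state.

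\emph{Few monitors are called.} Fix the query, the secret list and the values $\tilde x_i$. An index passes Line~\ref{line:filter} exactly when $G_i\ge a_i$, for some fixed integer $a_i\ge0$. Given that it passes, with probability $1/8$ we have $G_i\ge a_i+3$, and then $\tau_i\ge\tilde x_i+u$. A passing index has $\tilde x_i\le2r^2$, so $x_i\le\tilde x_i+u$ by (v). In that case $x_i\le\tau_i$, and the monitor raises an alarm. The $G_i$ are independent. So, except with probability $\delta/10$, every round makes only $O(\log(Q/\delta))$ calls to the monitors $\cM_i$.

\emph{Resources.} The $\wO(K+d)$ oblivious structures take $\wO((K+d)S(n/K))$ bits. Everything else takes $\wO(n)$ bits, which is no more. A query applies $\wO(1)$ JL maps, because each secret repetition shares one seed. It also makes $\wO(1)$ monitor calls and $\wO(K)$ calls in low dimension. The time is $\wO(d+K\,t(n/K))$. Including the bound on list lengths from Section~\ref{sec:search}, the total failure probability is less than $\delta$.

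If $d\le n$, take $K=d$ and use $d\,S(n/d)\le S(n)$. If $d>n$, omit the public and secret parts and let Line~\ref{line:second} run over all of $[n]$. The same proof then gives $\wO(n)$ bits and time $\wO(d)$.
\end{proof}

\begin{remark}[Nearest Neighbors]
To approximate the nearest neighbor when no radius is given, build the structure for $\wO(1)$ radii in a geometric progression with ratio $1+\eps$, and return the answer at the smallest radius that gives one. Each structure faces an adaptive adversary, so a union bound applies.
\end{remark}

\section{A Lower Bound for Black-Box Reductions}\label{sec:lower}
A \emph{$(\sigma,\kappa)$-reduction} first chooses a possibly random list of pairs $(A,\omega)$ with $\sum|A|\le\sigma n$. To answer a query $q$, it performs at most $\kappa$ operations. Each is a check of $q$ against a point, or a call $\cD(A,\omega)(q)$ for a listed pair. It has unlimited computation and memory, but no other access to the problem. The algorithm of Theorem~\ref{thm:general} is of this form, with $\sigma=\wO(1+\Lambda/K)$ and $\kappa=\wO(K)$.

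\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Call a set \emph{large} if it has at least $n/(100\kappa)$ points. The reduction lists at most $b=100\sigma\kappa$ pairs with a large set. Let $Q=2(b+1)$, $W=10Q$ and $\xi=1/(100(\kappa+1)W)$.

\emph{The instance.} The dataset is $[n]$, and seeds are uniform in $[W]$. A query is a pair $(B,i)$, where $i\in[Q]$ and $B\subseteq[W]$ has at most $Q$ elements. Thus $\log_2|U|=O(\sigma\kappa)$.

For each $i$, independently choose a uniform point $z_i$ and a partial coloring of $[n]$. Each point independently receives each color in $[W]$ with probability $\xi$, and otherwise it stays uncolored. The query $(B,i)$ is at distance $1$ from $z_i$, at distance $2$ from the other colored points, and at distance $3$ from the remaining points. All other pairs of distinct elements are at distance $2$. This defines a metric.

\emph{The scheme.} On query $(B,i)$, the structure $\cD(A,\omega)$ answers $\perp$ if $\omega\in B$. Otherwise, if $A$ is large and contains a point of color $\omega$, it returns the first such point. Failing that, it returns $z_i$ if $z_i\in A$, and $\perp$ if not. It errs only when $\omega\in B$, which has probability at most $1/10$.

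\emph{The adversary.} Start with $B=\emptyset$. In round $i$ ask $(B,i)$, and if the answer has a color, add that color to $B$.

Condition on everything before round $i$, and consider a \emph{null execution} of this round. In it, a call with $A$ large and $\omega\notin B$ returns the first point of color $\omega$, or $\perp$ if there is none. All other calls return $\perp$. A check reports gray for a point already returned in this round, and far for any other point. This execution is independent of $z_i$. Consider three events.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item The point $z_i$ lies in a small set that is called, or it is checked, returned or output. This has probability at most $0.01+(\kappa+1)/n\le0.02$.
\item A colored point is checked or output without having been returned. Earlier answers only exclude some colors for such a point, which cannot raise its chance of being colored. So this has probability at most $(\kappa+1)W\xi=0.01$.
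\item For some listed pair $(A,\omega)$ with $A$ large, $A$ has no point of color $\omega$. This has probability at most $b\,e^{-\xi n/(100\kappa)}\le0.01$, by the assumption on $n$.
\end{enumerate}
Call the round \emph{typical} if none of these occurs. In a typical round the real and null executions coincide. The output is then either an error or a point returned by a large structure whose seed is not yet in $B$. The second case adds that seed to $B$, so it occurs at most $b$ times.

By Markov's inequality, with probability at least $0.92$ there are at least $Q/2=b+1$ typical rounds. One of them must be an error. Averaging over the choice of the instance completes the proof.
\end{proof}

\section{Fairness Implies Robustness for Estimation}\label{sec:sums}
Here the appropriate form of fairness is to sample each point at a rate exactly equal to its weight. The estimate is then computed from the sampling process alone. We assume exact real arithmetic in this section.

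\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Place the points at the leaves of a complete binary tree of depth $h$. At each node keep an oblivious estimator for the points below it, with error reduced to $\delta/(8nQ)$ by taking medians. An update changes one leaf and the $h+1$ estimators on its path to the root. We allow empty leaves, of weight zero.

Fix a query for which all estimates are accurate. Let $Z$ be the true sum and $\widehat Z$ the estimate at the root. If $\widehat Z=0$, answer $0$. Otherwise, propose a point by walking down from the root, choosing each child with probability proportional to its estimate. The probability $\pi(p)$ of proposing $p$ is known once $p$ is reached. With $\gamma=1/(10h)$, it satisfies
\[
\pi(p)\ge\Big(\frac{1-\gamma}{1+\gamma}\Big)^h\,\frac{w(q,p)}Z\ge0.8\,\frac{w(q,p)}Z .
\]
Make proposals at the arrival times of a simulated Poisson process of rate $2\widehat Z$. Accept a proposed point $p$ with probability $w(q,p)/(2\widehat Z\pi(p))$, which is at most $1$ because $\widehat Z\ge0.9Z$. By thinning, each point $p$ is accepted at rate exactly $w(q,p)$, whatever the estimates were.

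Let $t_k$ be the time of the $k$-th acceptance, for $k=\Theta(\eps^{-2}\log(Q/\delta))$, and answer $k/t_k$. The variable $Zt_k$ is a sum of $k$ independent standard exponentials. So the answer is $(1\pm\eps)Z$ except with probability $\delta/(4Q)$. A proposal is accepted with probability $Z/(2\widehat Z)\ge0.45$, so $O(k)$ proposals suffice except with probability $\delta/(4Q)$. Each proposal uses $O(h)$ estimates.

Now consider an ideal algorithm that computes $Z$ exactly and samples its answer from the same distribution. In the ideal game, all queries and updates are independent of the estimators' seeds. With probability at least $1-\delta/4$, all estimates for those queries are therefore accurate. The real and ideal games can be coupled to agree until the first inaccurate estimate, and the theorem follows.
\end{proof}

Kernel density estimators usually also have an additive error, proportional to $\mu|A|$ for a density threshold $\mu$. This is a relative error for the weights $w(q,p)+\mu$, so the theorem applies to them as well.

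\section{Conclusion}
Any oblivious algorithm for Euclidean ANN can be made robust with polylogarithmic overhead in space, and the dataset need not be kept. In general metric spaces, black-box robustness has a cost of $\widetilde\Theta(\min\{\log|U|,Q\})$ that can be moved freely between space and time. Two questions remain. Can Euclidean geometry be used to obtain space $\wO(S(n))$ and query time $\wO(d+t(n))$ at once, for every oblivious algorithm? Can the space bound of Theorem~\ref{thm:main} be achieved when the adversary also inserts and deletes points adaptively?

\appendix
\section{Notation Table}\label{app:notation}
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|l|}
\hline
\textbf{Notation} & \textbf{Description}\\ \hline
$n,\ d,\ Q$ & Number of points, dimension, number of adaptive queries\\ \hline
$U,\ \Lambda$ & Set of possible queries, and $\min\{\log_2|U|,Q\}$\\ \hline
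$\cD(A,\omega)$ & Oblivious structure on the set $A$ with seed $\omega$\\ \hline
$S(m),\ t(m)$ & Its space and query time on $m$ points\\ \hline
$K,\ m=2^h$ & Columns and rows of the array of points\\ \hline
$\theta$ & Success probability that makes a query heavy\\ \hline
$N,\ T,\ J$ & Public samples per level, secret samples per level, secret repetitions\\ \hline
$v,\ g,\ y$ & Target of a node, target of its child, estimate of $\|g-v\|^2$\\ \hline
$H,\ s_\ell,\ M$ & Level of the root, slack at level $\ell$, bound on moves of a node\\ \hline
$\cV_i,\ \cM_i$ & Monitors for public and for secret candidates\\ \hline
\end{tabular}
\end{center}

\end{document}
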